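\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\sG}{\mathsf G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eqd}{\stackrel{d}{=}}
\DeclareMathOperator{\Var}{Var}
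\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}

\title[Density of states of multichannel wires]{On the density of states of multichannel disordered wires at zero energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the integrated density of states $\cN(\eps)$ near zero energy for random block Jacobi operators with any number $W$ of channels and non-commuting transfer matrices. We first reduce the problem to scalar chains by a triangular factorization. When the transfer matrices generate a connected reductive group, we deduce that $\cN(\eps)\log^2\eps$ converges, and we identify the limit as a variance attached to the vanishing Lyapunov exponents. This establishes the Dyson singularity in multichannel wires at any strength of the disorder. In particular, nearest-neighbour hopping with iid bonds on a strip has this singularity if and only if the width is odd. For chiral wires with orthogonally or unitarily invariant blocks, we also find the exact order of $\cN(\eps)$ in the Griffiths phases, in terms of two scalar Kesten conditions. For Gaussian blocks and even $W$ the order is $\eps^\beta\log(1/\eps)$, as predicted by Brouwer, Mudry and Furusaki. We show that this last law is not universal.
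\end{abstract}
\maketitle

\section{Introduction}

\subsection{Disordered wires: definition and density of states}

A disordered wire with $W$ channels is a random block Jacobi operator
\begin{align}\label{eq:H}
(H\psi)_n=J_{n+1}^*\psi_{n+1}+V_n\psi_n+J_n\psi_{n-1},\qquad \psi_n\in\F^W,\quad n\in\Z .
\end{align}
Here $\F$ is $\R$ or $\C$, the pairs $(J_n,V_n)$ are iid, $J_n$ is invertible and $V_n=V_n^*$. We put $\beta=\dim_\R\F$, and we write $\cN_H(\eps)$ for the mean number of eigenvalues in $[-\eps,\eps]$ per unit length. The equation $H\psi=0$ says that the vectors $\phi_n=(J_{n+1}^*\psi_{n+1},\psi_n)$ satisfy $\phi_n=T_n\phi_{n-1}$, with the iid transfer matrices
\begin{align}\label{eq:T}
T_n=\begin{pmatrix}-V_n(J_n^*)^{-1}&-J_n\\ (J_n^*)^{-1}&0\end{pmatrix}.
\end{align}

For $W=1$ and $V_n=0$, the states accumulate at zero energy:
\begin{align}\label{eq:dyson1}
\cN_H(\eps)\sim \frac{\Var(\log|J_1|)}{\log^2\eps},\qquad \eps\to0 .
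\end{align}
Dyson \cite{Dyson} found this in an exactly solvable case. Eggarter and Riedinger \cite{ER} explained it by a random walk argument, and Kotowski and Vir\'ag \cite{KV} proved it for general hopping laws.

A wire is called chiral if it consists of two sublattices and all hopping goes from one to the other. The basic example is $\left(\begin{smallmatrix}0&D\\ D^*&0\end{smallmatrix}\right)$, where
\begin{align}\label{eq:D}
(D\psi)_n=A_n\psi_n-B_n\psi_{n-1}
\end{align}
and $(A_n)$, $(B_n)$ are independent iid sequences of invertible $W\times W$ matrices. We write $\cN_D(\eps)$ for the mean number of singular values of $D$ in $[0,\eps]$ per unit length.

In this paper we determine what becomes of \eqref{eq:dyson1} when $W\geq2$.

\subsection{Motivation and related work}

Brouwer, Mudry, Simons and Altland \cite{BMSA} predicted that a chiral wire without dimerization has a vanishing Lyapunov exponent exactly when $W$ is odd. Brouwer, Mudry and Furusaki \cite{BMF} then predicted an even--odd law for the density of states. In integrated form it reads
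\begin{align}\label{eq:BMF}
\cN(\eps)\propto
\begin{cases}
1/\log^2\eps,& W\text{ odd},\\
\eps^\beta\log(1/\eps),& W\text{ even}.
\end{cases}
\end{align}
Their derivation uses a Fokker--Planck equation for weak isotropic disorder. It was developed further in \cite{TBFM}, and an isotropic white noise model was solved by Grabsch and Texier \cite{GT}.

Motrunich, Damle and Huse \cite{MDH} argued that the law $1/\log^2\eps$ marks the transitions between distinct localized phases, also in superconducting wires. On both sides of a transition they predicted Griffiths phases, in which $\cN$ is a power of $\eps$ with a varying exponent. For one channel such powers are described in \cite{BCGL}. Gruzberg, Read and Vishveshwara \cite{GRV} argued that the same critical behaviour is shared by five symmetry classes, for any number of channels.

The rigorous asymptotics that we know of concern models in which a scalar random walk is present from the start. Besides \cite{KV}, these are the random hopping models of Dorsch and Schulz-Baldes \cite{DSB} and the generalized Su--Schrieffer--Heeger chains of De Moor, Sadel and Schulz-Baldes \cite{DSS}, whose reduced transfer matrices commute at zero energy. For strips there are the general bound $\cN(\eps)=O(1/|\log\eps|)$ of Craig and Simon \cite{CS}, H\"older bounds when no Lyapunov exponent vanishes (see \cite{KLS}), and Shapiro's study of localization in chiral strips \cite{Shapiro}. To our knowledge, neither line of \eqref{eq:BMF} has been proved for coupled channels with non-commuting transfer matrices.

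Our method comes from a different problem. Ko\l{}odziejek and Szpojankowski \cite{KS} study matrix perpetuities with orthogonally invariant coefficients. They replace the coefficient by a Cholesky factor and observe that principal submatrices then obey closed equations. As a result, a scalar Kesten condition governs the spectral tail. For Lyapunov exponents, the use of invariance in this way goes back to Newman \cite{Newman}. We apply the triangular factorization to the operator itself, and to channels in the middle of the Lyapunov spectrum.

\subsection{First result: triangular reduction and the Dyson singularity}

Let $\gamma_1\geq\dots\geq\gamma_{2W}$ be the Lyapunov exponents of \eqref{eq:T}. Suppose that the transfer matrices, grouped in blocks of a fixed length if necessary, generate a group whose Zariski closure is connected and reductive. Under a fractional moment condition, Theorem \ref{thm:dyson} states that
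\begin{align}\label{eq:intro1}
\lim_{\eps\to0}\cN_H(\eps)\log^2\eps=\frac{\Sigma^2}{2},
\end{align}
where $\Sigma^2$ is the mean of the limit law of
\[
\frac1n\sum_{i\colon\gamma_i=0}\log^2 s_i(T_n\cdots T_1)
\]
and $s_i$ denotes the $i$th largest singular value. No invariance, chiral symmetry or smallness of the disorder is assumed.

As an application, consider nearest-neighbour hopping on $\Z\times\{1,\dots,W\}$ with iid real bonds. Corollary \ref{cor:strip} shows that the limit \eqref{eq:intro1} is positive for every odd $W$, while $\cN_H(\eps)\leq C\eps^c$ for every even $W$.

\subsection{Second result: Griffiths singularities under orthogonal invariance}

Let $A_n$ and $B_n$ in \eqref{eq:D} be invariant under multiplication by orthogonal matrices on either side (unitary matrices if $\F=\C$). Let $x_k$ be the $k$th diagonal entry of the triangular factor of $A_1^{-1}B_1$. The Lyapunov exponents of $(A_n^{-1}B_n)$ are then $\E[\log x_k]$. Suppose that $\nu$ of them are positive and the others negative, where $1\leq\nu<W$. Let $\alpha_\pm>0$ solve the Kesten conditions
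\[
\E[x_{\nu+1}^{\alpha_-}]=1,\qquad \E[x_\nu^{-\alpha_+}]=1,
\]
with $\alpha_\pm=\infty$ if there is no solution. Under a moment condition, Theorem \ref{thm:griffiths} states that, with $\alpha=\min\{\alpha_-,\alpha_+\}$,
\begin{align}\label{eq:intro2}
\cN_D(\eps)\asymp
\begin{cases}
\eps^{\alpha},&\alpha<\beta,\\
\eps^\beta\log(1/\eps),&\alpha=\beta,\\
\eps^\beta,&\alpha>\beta .
\end{cases}
\end{align}
The exponents $\alpha_\pm$ come from two scalar perpetuities. The exponent $\beta$ comes from the angle between the stable and unstable subspaces. The logarithm appears when the two mechanisms have equal strength.

For identically distributed Gaussian blocks and even $W$ we have $\alpha=\beta$, and we obtain both lines of \eqref{eq:BMF}. For general identically distributed invariant blocks, the second line holds if and only if a certain covariance vanishes, and all three cases of \eqref{eq:intro2} occur. This agrees with the observation in \cite{BMF2} that the Fokker--Planck description of chiral wires contains an additional non-universal parameter.

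\subsection{Zariski density and invariance assumptions}

The first result needs only an algebraic condition on the support of the disorder, and it gives an exact constant. The second needs invariance, and it gives matching bounds up to constant factors. We do not prove that the ratio of the two sides of \eqref{eq:intro2} converges. For the lattice strip of even width, which is not invariant, we do not identify the exponent. All statements concern the integrated density of states, not its derivative.

\subsection{Organization of the paper}

Section \ref{sec:prelim} fixes the notation and states the results that we quote. Section \ref{sec:reduction} reduces a wire to scalar channels, and Section \ref{sec:dyson} treats the Dyson singularity. In Section \ref{sec:invariance} we compress the Green kernel of an invariant wire. The Griffiths phases and the even--odd law are the subject of Section \ref{sec:griffiths}. Appendix \ref{app:strip} verifies our hypotheses for the lattice strip.

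\section{Preliminaries}\label{sec:prelim}

\begin{notation}
We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm. ``Unitary'' means orthogonal when $\F=\R$. The positive constants $c,C$ may depend on the law of the disorder and may change from line to line. We write $f\asymp g$ if $cg\leq f\leq Cg$.

A random invertible matrix $M$ \emph{has a fractional moment} if $\E[(\|M\|+\|M^{-1}\|)^\eta]<\infty$ for some $\eta>0$. In that case, outside an event of probability $C/L$, $L$ copies of $M$ all satisfy $\|M^{\pm1}\|\leq L^{2/\eta}$.
\end{notation}

\subsection{Counting small singular values}

For a matrix $K$, possibly rectangular, let $n(\eps;K)$ be the largest dimension of a subspace on which $|K\psi|\leq\eps|\psi|$. This is the number of eigenvalues of $K^*K$ in $[0,\eps^2]$. It is additive over direct sums, and the min-max principle gives two further properties.
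\begin{enumerate}
\item[(N1)] Deleting $r$ rows or $r$ columns, or adding a matrix of rank $r$, changes $n(\eps;K)$ by at most $r$.
\item[(N2)] If $\|P^{\pm1}\|,\|Q^{\pm1}\|\leq b$, then $n(\eps/b^2;K)\leq n(\eps;PKQ)\leq n(b^2\eps;K)$.
\end{enumerate}

Let $K$ be $H$ or $D$, and let $K_L$ be its restriction to the sites $1,\dots,L$. By (N1), the function $L\mapsto\E[n(\eps;K_L)]$ is additive up to an error of at most $2W$. Hence $\cN_K(\eps)=\lim_L L^{-1}\E[n(\eps;K_L)]$ exists, and
\begin{align}\label{eq:box}
\bigl|\cN_K(\eps)-L^{-1}\E[n(\eps;K_L)]\bigr|\leq 2W/L\qquad\text{for all }L\text{ and }\eps .
\end{align}

\begin{defin}\label{def:equiv}
Let $(K_L)$ and $(K'_L)$ be random matrices with $O(L)$ columns. We write $K_L\approx K'_L$ if there is a constant $C$ with the following property. For each $L\geq2$, outside an event of probability $C/L$,
\[
n(\eps;K_L)\leq n(L^C\eps;K_L')+C\quad\text{and}\quad n(\eps;K'_L)\leq n(L^C\eps;K_L)+C
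\]
for all $\eps\leq L^{-C}$.
\end{defin}

This relation is transitive. It is preserved by deleting boundedly many rows or columns, by adding an identity block, and by multiplying by matrices whose norms and inverse norms are at most $L^C$ outside an event of probability $C/L$. The exceptional event contributes only $O(1)$ to $\E[n(\eps;K_L)]$.

\subsection{Random walks on reductive groups}

Let $\sG\subset \mathrm{GL}_d(\R)$ be the group of real points of a connected reductive algebraic group, with Lie algebra $\fg$. For a suitable scalar product on $\R^d$ there is an Iwasawa decomposition $\sG=\mathsf K\exp(\fa)\mathsf U$ with $\mathsf K\subset O(d)$. There is also an orthonormal basis in which
\[
\exp(x)=\diag(e^{\chi_1(x)},\dots,e^{\chi_d(x)}),\qquad x\in\fa .
\]
The linear forms $\chi_i$ are the weights. Every $u\in\mathsf U$ has unit diagonal, and an off-diagonal entry $u_{ij}$ vanishes unless $\chi_i-\chi_j$ is a nonempty sum of positive restricted roots.

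Let $\mathcal P$ be the flag variety of $\sG$. If $\xi\in\mathcal P$ is represented by $k\in\mathsf K$, the Iwasawa cocycle is defined by $gk\in\mathsf K\exp(\mathsf c(g,\xi))\mathsf U$. The Cartan projection $\kappa(g)\in\fa$ has the property that the singular values of $g$ are the numbers $e^{\chi_i(\kappa(g))}$.

The next theorem collects results of Guivarc'h and Raugi \cite{GR}, Goldsheid and Margulis \cite{GM}, and Goldsheid and Guivarc'h \cite{GG}. For this form see \cite[Chapters 10, 11 and 13]{BQ}.

\begin{thm}\label{thm:BQ}
Let $(g_n)$ be iid elements of $\sG$ with a fractional moment, whose support generates a Zariski dense subgroup.
\begin{enumerate}[(a)]
\item There is a unique stationary probability measure $\varpi$ on $\mathcal P$. Every positive restricted root is strictly positive at $\lambda=\int\E[\mathsf c(g_1,\xi)]\,\varpi(d\xi)$.
\item There is a continuous $f\colon\mathcal P\to\fa$ with $\E[\mathsf c(g_1,\xi)]-\lambda=f(\xi)-\E[f(g_1\xi)]$ for all $\xi$.
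\item For every $\xi$, the vectors
\[
n^{-1/2}\bigl(\mathsf c(g_n\cdots g_1,\xi)-n\lambda\bigr)\quad\text{and}\quad n^{-1/2}\bigl(\kappa(g_n\cdots g_1)-n\lambda\bigr)
\]
converge in law to the same centred Gaussian vector $\zeta$. The support of $\zeta$ contains $\fa\cap[\fg,\fg]$.
\end{enumerate}
\end{thm}

\subsection{Scalar perpetuities}

The first bound below is due to Kesten \cite{Kesten} and Goldie \cite[Theorem 4.1]{Goldie}. The second is Cram\'er's ruin estimate \cite[Section XII.5]{Feller}.

\begin{thm}\label{thm:goldie}
Let $(x^{(j)},y^{(j)})$ be iid copies of a pair $(x,y)$ of positive random variables. Assume that $\log x$ is non-arithmetic, that $\E[x^\alpha]=1$, and that $\E[x^s+y^s]<\infty$ for some $s>\alpha>0$. Then, for $u\geq1$,
\[
\P\Bigl(\sum_{j\geq0}x^{(1)}\cdots x^{(j)}y^{(j+1)}>u\Bigr)\leq Cu^{-\alpha},\qquad
\P\Bigl(\sup_{j\geq0}x^{(1)}\cdots x^{(j)}>u\Bigr)\geq cu^{-\alpha}.
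\]
\end{thm}

\section{Reduction to scalar channels}\label{sec:reduction}

For a sequence $g=(g_n)$ of $d\times d$ matrices, let $\Delta_L(g)$ be the matrix of the map
\[
(\phi_0,\dots,\phi_L)\longmapsto(\phi_n-g_n\phi_{n-1})_{1\leq n\leq L}.
\]
For a real sequence $S=(S_n)$, we write $\Delta_L[S]$ for $\Delta_L(g)$ with the scalars $g_n=e^{S_n-S_{n-1}}$.

\subsection{First-order form}

\begin{lemma}\label{lem:first}
Assume that $J_1$ has a fractional moment and that $\E[\|V_1\|^\eta]<\infty$ for some $\eta>0$. Fix $q\geq1$ and put $g_n=T_{qn}\cdots T_{q(n-1)+1}$. Then $H_{qL}\approx\Delta_L(g)$.
\end{lemma}

\begin{proof}
Let $\ell=qL$ and write $\phi_n=(y_n,z_n)$ for $0\leq n\leq\ell$. Take as new unknowns
\[
\psi_0=z_0,\qquad \psi_n=(J_n^*)^{-1}y_{n-1}\quad(1\leq n\leq\ell+1),\qquad w_n=z_n-\psi_n\quad(1\leq n\leq\ell),
\]
and put $w_0=0$. By \eqref{eq:T},
\[
\phi_n-T_n\phi_{n-1}=\bigl((H\psi)_n+J_nw_{n-1},\,w_n\bigr).
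\]
Thus $\Delta_\ell(T)=P(\tilde H\oplus1)Q$, where $\tilde H$ is $H_\ell$ with $2W$ additional columns. The matrices $P^{\pm1}$ and $Q^{\pm1}$ are banded, and their blocks are constant or equal, up to sign and adjoint, to some $J_n^{\pm1}$. Hence $H_\ell\approx\Delta_\ell(T)$.

Next take as unknowns the vectors $\phi_{qn}$ and the residuals $\rho_m=\phi_m-T_m\phi_{m-1}$ for $m\notin q\Z$. The row with index $qn$ becomes $\phi_{qn}-g_n\phi_{q(n-1)}$ plus a combination of the $\rho_m$ with $q(n-1)<m<qn$. So $\Delta_\ell(T)=P'(\Delta_L(g)\oplus1)Q'$, where $P'$, $Q'$ and their inverses are banded and built from products of at most $q$ transfer matrices. The claim follows.
\end{proof}

\subsection{Triangular form}

\begin{defin}\label{def:tri}
An iid sequence $(g_n)$ in $\mathrm{GL}_d(\F)$ with a fractional moment \emph{has a triangular form} if there are random unitary matrices $k_n$, $n\geq0$, and constants $\gamma_1\geq\dots\geq\gamma_d$ such that $r_n=k_n^*g_nk_{n-1}$ has positive diagonal and the following hold.
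\begin{enumerate}[(i)]
\item For $i\neq j$ we have $(r_n)_{ij}=0$ unless $\gamma_i>\gamma_j$.
\item For each $i$,
\[
S^i_n:=\sum_{m=1}^n\log(r_m)_{ii}=n\gamma_i+M_n^i+O(1),
\]
with a deterministic bound on the error. Here $M^i$ is a martingale with stationary ergodic increments, and $\E[e^{c|M^i_n-M^i_{n-1}|}\mid\mathcal F_{n-1}]\leq C$ for its filtration $(\mathcal F_n)$.
\end{enumerate}
We write $\sigma_i^2$ for the variance of an increment of $M^i$.
\end{defin}

\begin{lemma}\label{lem:iwasawa}
Under the assumptions of Theorem \ref{thm:BQ}, and after reordering the basis, $(g_n)$ has a triangular form with $\gamma_i=\chi_i(\lambda)$ and $\sigma_i^2=\Var\chi_i(\zeta)$.
\end{lemma}

\begin{proof}
Let $\xi_0$ have law $\varpi$ and be independent of $(g_n)$, and let $k_0\in\mathsf K$ represent it. Define $k_n\in\mathsf K$ and $r_n\in\exp(\fa)\mathsf U$ by $g_nk_{n-1}=k_nr_n$. Then $k_n$ represents $\xi_n=g_n\xi_{n-1}$, and $\log(r_n)_{ii}=\chi_i(\mathsf c(g_n,\xi_{n-1}))$.

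If $i\neq j$ and $(r_n)_{ij}\neq0$, then $\chi_i-\chi_j$ is a nonempty sum of positive roots. Theorem \ref{thm:BQ}(a) then gives $\gamma_i>\gamma_j$, which is (i).

By Theorem \ref{thm:BQ}(b), the vectors $\mathsf c(g_n,\xi_{n-1})-\lambda+f(\xi_n)-f(\xi_{n-1})$ are martingale differences. They are stationary, and they are ergodic because $\varpi$ is unique. Their norms are at most $C\log(2+\|g_n\|+\|g_n^{-1}\|)$. This gives (ii). The martingale central limit theorem and Theorem \ref{thm:BQ}(c) identify $\sigma_i^2$.
\end{proof}

Only the channels without drift carry very small singular values.

\begin{proposition}\label{prop:channels}
If $(g_n)$ has a triangular form, then
\[
\Delta_L(g)\approx\bigoplus_{i\colon\gamma_i=0}\Delta_L[S^i].
\]
\end{proposition}

\begin{proof}
The substitution $\phi_n=k_n\psi_n$ shows that $\Delta_L(g)$ and $\Delta_L(r)$ differ by unitary factors. Order the rows and columns of $\Delta_L(r)$ by the channel $i$. The matrix is then block upper triangular, with diagonal blocks $\Delta_L[S^i]$. Outside an event of probability $C/L$, all its blocks have norm at most $L^C$.

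Suppose $\gamma_i<0$, and delete the column of $\psi_0$ in channel $i$. The diagonal block becomes square, and the nonzero entries of its inverse are $e^{S^i_n-S^i_m}$ with $m\leq n$. If $\gamma_i>0$, delete the column of $\psi_L$ instead. The nonzero entries of the inverse are then $-e^{S^i_n-S^i_m}$ with $m>n$. In both cases Definition \ref{def:tri}(ii) gives, for a small $\delta>0$,
\[
\E\bigl[e^{\delta(S_n^i-S_m^i)}\bigr]\leq Ce^{(C\delta^2-\delta|\gamma_i|)|n-m|}\leq C .
\]
So all these entries are at most $L^{3/\delta}$ in modulus, outside an event of probability $C/L$.

Now group the channels according to the sign of $\gamma_i$. The resulting matrix is
\[
\begin{pmatrix}X_+&Y_1&Y_2\\0&X_0&Y_3\\0&0&X_-\end{pmatrix}
=\begin{pmatrix}1&0&0\\0&1&Y_3\\0&0&X_-\end{pmatrix}
\begin{pmatrix}1&0&0\\0&X_0&0\\0&0&1\end{pmatrix}
\begin{pmatrix}X_+&Y_1&Y_2\\0&1&0\\0&0&1\end{pmatrix}.
\]
The matrices $X_\pm$ are block triangular with at most $d$ diagonal blocks, so $\|X_\pm^{-1}\|\leq L^C$. Hence the two outer factors and their inverses have norm at most $L^C$. Finally, Definition \ref{def:tri}(i) shows that $X_0$ is the direct sum in the statement.
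\end{proof}

\section{The Dyson singularity}\label{sec:dyson}

\begin{thm}\label{thm:dyson}
Let $H$ be the wire \eqref{eq:H}. Assume that
\begin{enumerate}[(i)]
\item $J_1$ has a fractional moment and $\E[\|V_1\|^\eta]<\infty$ for some $\eta>0$,
\item for some $q\geq1$, the support of $T_q\cdots T_1$ generates a group whose real Zariski closure $\sG$ is Zariski connected and reductive.
\end{enumerate}
Let $I_0$ be the set of indices of the vanishing Lyapunov exponents of $(T_n)$. Then $n^{-1}\sum_{i\in I_0}\log^2s_i(T_n\cdots T_1)$ converges in law as $n\to\infty$ along multiples of $q$. If $\Sigma^2$ is the mean of the limit, then
\[
\lim_{\eps\to0}\cN_H(\eps)\log^2\eps=\frac{\Sigma^2}{2}.
\]
We have $\Sigma^2>0$ whenever some weight of $\sG$ vanishes at $\lambda$ but not on all of $\fa\cap[\fg,\fg]$. If $I_0$ is empty, then $\cN_H(\eps)\leq C\eps^c$.
\end{thm}

\begin{remark}
Suppose that $\sG$ is semisimple and has no zero weight. Then $\Sigma^2>0$ if and only if a Lyapunov exponent vanishes. This covers the standard representation of $\mathrm{SO}(W,W)$ for $W\geq2$, which describes superconducting wires without time-reversal or spin-rotation symmetry. Whenever the transfer matrices are Zariski dense in this group, we obtain the critical behaviour predicted in \cite{MDH,GRV}.
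\end{remark}

\begin{corollary}\label{cor:strip}
Let $(H\psi)_v=\sum_{v'\sim v}t_{vv'}\psi_{v'}$ on the graph $\Z\times\{1,\dots,W\}$, where the bonds carry iid real weights $t_{vv'}=t_{v'v}$. Assume that $|t|$ is not a.s.\ constant and that $\E[|t|^\eta+|t|^{-\eta}]<\infty$ for some $\eta>0$. If $W$ is odd, then $\cN_H(\eps)\log^2\eps$ converges to a finite positive limit. If $W$ is even, then $\cN_H(\eps)\leq C\eps^c$.
\end{corollary}

Theorem \ref{thm:dyson} is proved in Section \ref{sec:proofdyson}, after two lemmas on a single channel. The corollary is deduced from it in Appendix \ref{app:strip}.

\subsection{Auxiliary lemmas}

For a real sequence $S_0,\dots,S_L$ and $h>0$, let $\cO_L(h;S)$ be the largest $r\geq0$ for which there are indices $0\leq m_0<n_1<m_1<\dots<n_r<m_r\leq L$ with
\[
S_{n_i}-\max\{S_{m_{i-1}},S_{m_i}\}\geq h,\qquad i=1,\dots,r .
\]
The link between such oscillations and small eigenvalues is known for scalar chains; see \cite{BF,KV}. The Brownian computation below is that of Neveu and Pitman \cite{NP}. We include proofs in the form that we need.

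\begin{lemma}\label{lem:osc}
Let $b=\max_{1\leq n\leq L}|S_n-S_{n-1}|$. Then
\[
n\bigl(2e^{b-h};\Delta_L[S]\bigr)\geq\cO_L(h;S),\qquad
n\bigl(e^{-h}/(2L);\Delta_L[S]\bigr)\leq\cO_L(h;S)+2 .
\]
\end{lemma}

\begin{proof}
Write $\Delta=\Delta_L[S]$. Given indices as above, put $\psi^i_n=e^{S_n-S_{n_i}}$ for $m_{i-1}<n<m_i$ and $\psi^i_n=0$ otherwise. Then $|\psi^i|\geq1$. The vector $\Delta\psi^i$ is supported on $\{m_{i-1}+1,m_i\}$, and its two entries are at most $e^{b-h}$ in modulus. The $\psi^i$ have disjoint supports, and so do the $\Delta\psi^i$. This proves the first bound.

For the second, let $I(n)$ be the largest interval in $\{0,\dots,L\}$ that contains $n$ and on which $S>S_n-h$. Call $n$ a peak if $I(n)$ contains neither $0$ nor $L$, and $n$ is the leftmost maximizer of $S$ on $I(n)$.

Between two peaks $n<n'$, the sequence drops to $\min\{S_n,S_{n'}\}-h$ or below. Indeed, otherwise $n\in I(n')$ when $S_n\geq S_{n'}$, and $n'\in I(n)$ when $S_n<S_{n'}$, and both are impossible. The sequence also drops by at least $h$ before the first peak and after the last. So there are at most $\cO_L(h;S)$ peaks.

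Let $\mathcal Z$ consist of the peaks together with $0$ and $L$. Every $I(n)$ meets $\mathcal Z$: if it contains neither $0$ nor $L$, then its leftmost maximizer is a peak. Let $\psi$ vanish on $\mathcal Z$ and put $f=\Delta\psi$. Sum the identity $e^{-S_m}\psi_m-e^{-S_{m-1}}\psi_{m-1}=e^{-S_m}f_m$ between $n$ and a point of $I(n)\cap\mathcal Z$. This gives
\[
|\psi_n|\leq\sum_{m\in I(n),\,m\geq1}e^{S_n-S_m}|f_m|\leq e^h\sqrt L\,|f| .
\]
Hence $|\psi|\leq Le^h|\Delta\psi|$ on a subspace of codimension at most $\cO_L(h;S)+2$.
\end{proof}

\begin{lemma}\label{lem:brown}
Let $S_n=M_n+O(1)$ be as in Definition \ref{def:tri}(ii), with zero drift and variance $\sigma^2$. For $a>0$, let $L=\lfloor ah^2\rfloor$, and let $h'/h\to1$ as $h\to\infty$. Then
\[
\lim_{a\to\infty}\limsup_{h\to\infty}\Bigl|\frac1a\E[\cO_L(h';S)]-\frac{\sigma^2}2\Bigr|=0 .
\]
\end{lemma}

\begin{proof}
Fix $a$. We first show that $\cO_L(h';S)$ is bounded in $L^2$ as $h\to\infty$. Let $\tau_0=0$, and let $\tau_j$ be the first $n>\tau_{j-1}$ with $|M_n-M_{\tau_{j-1}}|\geq h/4$. For large $h$, each interval $(m_{i-1},n_i]$ in the definition of $\cO_L(h';S)$ contains some $\tau_j$. Therefore
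\[
\cO_L(h';S)\leq16h^{-2}\sum_j(M_{\tau_j\wedge L}-M_{\tau_{j-1}\wedge L})^2 .
\]
Burkholder's inequalities give $\E[\cO_L(h';S)^2]\leq Ch^{-4}\E[M_L^4]\leq Ch^{-4}L^2\leq Ca^2$.

By the invariance principle for stationary ergodic martingale differences \cite[Theorem 18.3]{Bill}, the path $t\mapsto h^{-1}S_{\lfloor h^2t\rfloor}$ converges in law on $[0,a]$ to a Brownian motion $w$ of variance $\sigma^2$. Define $\cO_a(u;w)$ as above, with real times in $[0,a]$. Realize the convergence almost surely and use the $L^2$ bound. For every $\delta\in(0,1)$ we get
\begin{align*}
\E[\cO_a(1+\delta;w)]&\leq\liminf_{h\to\infty}\E[\cO_L(h';S)]\\
&\leq\limsup_{h\to\infty}\E[\cO_L(h';S)]\leq\E[\cO_a(1-\delta;w)].
\end{align*}
If $\sigma=0$, this finishes the proof.

Let $\sigma>0$. Wait until $w$ rises by $u$ above its running minimum. Then start afresh and wait until it falls by $u$ below its running maximum, and repeat. The number of such pairs completed by time $a$ equals $\cO_a(u;w)$. Indeed, the successive extrema form an admissible sequence of times. Conversely, by induction, the $i$th rise and the $i$th fall are completed no later than the times $n_i$ and $m_i$ of any admissible sequence.

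The waiting times are iid. By L\'evy's theorem, each has the law of the hitting time of $u$ by $|w|$, whose mean is $u^2/\sigma^2$. The renewal theorem gives $a^{-1}\E[\cO_a(u;w)]\to\sigma^2/(2u^2)$ as $a\to\infty$. It remains to let $\delta\to0$.
\end{proof}

\subsection{Proof of the theorem}\label{sec:proofdyson}

We isolate the main step, since it will be used again for $D$.

\begin{proposition}\label{prop:count}
Let $K$ be $H$ or $D$. Assume that $K_{qL}\approx\Delta_L(g)$, where $(g_n)$ has a triangular form. Then
\[
\lim_{\eps\to0}\cN_K(\eps)\log^2\eps=\frac1{2q}\sum_{i\colon\gamma_i=0}\sigma_i^2 .
\]
If no $\gamma_i$ vanishes, then $\cN_K(\eps)\leq C\eps^c$.
\end{proposition}

\begin{proof}
Outside an event of probability $C/L$, all increments of the $S^i$ up to time $L$ are at most $C\log L$ in modulus. By Proposition \ref{prop:channels} and Lemma \ref{lem:osc}, there is a constant $C$ such that, for all $L\geq2$ and $h>C\log L$,
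\begin{align}\label{eq:sandwich}
\begin{split}
\sum_{i\colon\gamma_i=0}\E[\cO_L(h+C\log L;S^i)]-C&\leq\E[n(e^{-h};K_{qL})]\\
&\leq\sum_{i\colon\gamma_i=0}\E[\cO_L(h-C\log L;S^i)]+C .
\end{split}
\end{align}
Take $L=\lfloor ah^2\rfloor$. By \eqref{eq:box},
\[
qh^2\cN_K(e^{-h})=\frac{h^2}{L}\Bigl(\E[n(e^{-h};K_{qL})]+O(1)\Bigr),
\]
where the error does not depend on $a$. Let $h\to\infty$ and then $a\to\infty$. Lemma \ref{lem:brown} gives the limit.

If no $\gamma_i$ vanishes, the sums in \eqref{eq:sandwich} are empty. Taking $L=\lfloor e^{h/(2C)}\rfloor$ in \eqref{eq:box} gives the power bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dyson}]
If $\F=\C$, regard $H$ as a real wire with $2W$ channels. This doubles both $\cN_H$ and the multiplicity of each singular value of $T_n\cdots T_1$. So we may assume that $\F=\R$.

Put $g_n=T_{qn}\cdots T_{q(n-1)+1}$. A fixed change of the scalar product preserves the relation $\approx$ and changes each $\log s_i$ by a bounded amount. Lemmas \ref{lem:first} and \ref{lem:iwasawa} and Proposition \ref{prop:count} therefore give
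\[
\lim_{\eps\to0}\cN_H(\eps)\log^2\eps=\frac1{2q}\sum_{i\colon\chi_i(\lambda)=0}\Var\chi_i(\zeta),
\]
together with the power bound when the sum is empty.

The logarithms of the singular values of $g_n\cdots g_1$ are $\chi_i(\kappa(g_n\cdots g_1))$. By Theorem \ref{thm:BQ}(c), with probability tending to one, those of rank in $I_0$ are the ones with $\chi_i(\lambda)=0$. Hence
\[
\frac1{qn}\sum_{i\in I_0}\log^2s_i(g_n\cdots g_1)\stackrel{d}{\longrightarrow}\frac1q\sum_{i\colon\chi_i(\lambda)=0}\chi_i(\zeta)^2 ,
\]
which identifies $\Sigma^2$. The positivity criterion follows from the statement on the support of $\zeta$.
\end{proof}

\section{Orthogonal invariance}\label{sec:invariance}

\subsection{Pivots and Lyapunov exponents}

\begin{defin}
A random invertible $W\times W$ matrix $M$ is \emph{isotropic} if $uMv\eqd M$ for all unitary $u,v$. It is \emph{conformal} if it is a.s.\ a multiple of a unitary matrix. The \emph{pivot} $\pi_k(M)$ is the $k$th diagonal entry of the Cholesky factor of $M^*M$. Equivalently, it is the distance from $Me_k$ to the span of $Me_1,\dots,Me_{k-1}$.
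\end{defin}

The law of an isotropic matrix is determined by that of its singular values. In particular, $M^*\eqd M$.

\begin{lemma}\label{lem:pivots}
Let $M$ be isotropic and $W\geq2$.
\begin{enumerate}[(a)]
\item $(\pi_k(M^{-1}))_{k\leq W}\eqd(1/\pi_{W+1-k}(M))_{k\leq W}$.
\item $\E[(\pi_{k+1}(M)/\pi_k(M))^\beta]=1$ for $1\leq k<W$.
\item If $M$ is not conformal, then neither $\pi_k(M)$ nor $\pi_{k+1}(M)/\pi_k(M)$ is concentrated on a countable set.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $M=ur$ with $u$ unitary and $r$ upper triangular with positive diagonal. Let $w$ be the permutation matrix that reverses the order. Then
\[
w(M^*)^{-1}w=(wuw)\bigl(w(r^*)^{-1}w\bigr),
\]
and the last factor is upper triangular with diagonal $(1/r_{W+1-k,W+1-k})_k$. The left-hand side has the law of $M^{-1}$.

(b) Let $N$ be the $2\times2$ Schur complement of the leading $(k-1)\times(k-1)$ block in the leading $(k+1)\times(k+1)$ block of $M^*M$. Its law is invariant under unitary conjugation, and
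\[
(\pi_{k+1}/\pi_k)^\beta=(\det N)^{\beta/2}N_{11}^{-\beta}.
\]
Let $v$ be uniform on the unit sphere of $\F^2=\R^{2\beta}$. Computing the volume of the ellipsoid $\{z^*Nz\leq1\}$ in polar coordinates gives $\E_v[(v^*Nv)^{-\beta}]=(\det N)^{-\beta/2}$.

(c) Condition on singular values $s_1,\dots,s_W$ that are not all equal. Both quantities are real-analytic functions of the Haar matrix $v$ in $\diag(s_i)v$. Evaluating at signed permutation matrices shows that they are nonconstant on each component of the group. So their conditional laws have no atoms.
\end{proof}

From now on $D$ is given by \eqref{eq:D}, the letters $A,B$ denote independent copies of $A_1,B_1$, and we assume the following.
\begin{enumerate}
\item[(I)] $W\geq2$. The matrices $A$ and $B$ are isotropic, have fractional moments, and are not both conformal.
\end{enumerate}
Put
\[
g_n=A_n^{-1}B_n,\qquad x_k=\pi_k(A^{-1})\,\pi_k(B),\qquad\gamma_k=\E[\log x_k].
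\]
By Lemma \ref{lem:pivots}(c), each $\log x_k$ is non-arithmetic.

\begin{lemma}\label{lem:isotri}
We have $\gamma_1>\dots>\gamma_W$, and these are the Lyapunov exponents of $(g_n)$. The sequence $(g_n)$ has a triangular form in which $S^k$ is a random walk with steps distributed as $\log x_k$.
\end{lemma}

\begin{proof}
The strict ordering follows from Lemma \ref{lem:pivots}(b),(c) and Jensen's inequality. Let $k_0=1$ and factor $g_nk_{n-1}=k_nr_n$, with $k_n$ unitary and $r_n$ upper triangular with positive diagonal. By right invariance the $r_n$ are iid.

To find their diagonal, write $B=ur$ in the same way. Then $A^{-1}B=(A^{-1}u)r$, where $A^{-1}u$ has the law of $A^{-1}$ and is independent of $r$. Diagonals of triangular matrices multiply, so $(\pi_k(A^{-1}B))_k\eqd(x_k)_k$. The identification of the Lyapunov exponents is Newman's formula \cite{Newman}.
\end{proof}

\subsection{Compression of the Green kernel}

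Assume that no $\gamma_k$ vanishes, and let $\nu$ be the number of positive ones. Put $\Pi_{n,m}=g_n\cdots g_{m+1}$ for $n\geq m$ and $\Pi_{n,m}=\Pi_{m,n}^{-1}$ for $n<m$.

Oseledets' theorem gives an invariant splitting $\F^W=E^u_n\oplus E^s_n$ with $\dim E^u_n=\nu$. The space $E_n^u$ consists of the vectors that decay in the past, and it is a function of $(g_m)_{m\leq n}$. The space $E_n^s$ consists of those that decay in the future, and it is a function of $(g_m)_{m>n}$. Let $P^u_n$ and $P^s_n$ be the associated projections. The Green kernel is
\[
G(n,m)=\begin{cases}P^s_n\Pi_{n,m}A_m^{-1},&m\leq n,\\ -P_n^u\Pi_{n,m}A_m^{-1},&m>n.\end{cases}
\]
It is stationary under shifts, and substitution shows that $DG=GD=1$. Its columns tend to zero at $\pm\infty$. It is the only right inverse of $D$ with this property, because a solution of $D\psi=0$ that tends to zero at both ends has $\psi_0\in E^u_0\cap E^s_0=\{0\}$.

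The next lemma adapts the compression identity of \cite[Section 4]{KS} to the quotient by $E^u_n$.

\begin{lemma}\label{lem:compress}
Let $\nu<W$. There are random $(W-\nu)\times(W-\nu)$ matrices $F_j$, $j\geq0$, and a $\nu\times(W-\nu)$ matrix $Z$ independent of them, such that
\begin{align}\label{eq:row}
\|G(0,-j)\|=\Bigl\|\begin{pmatrix}Z\\1\end{pmatrix}F_j\Bigr\|,\qquad j\geq0 .
\end{align}
They have the following properties.
\begin{enumerate}[(a)]
\item For every unit vector $v$,
\[
(|v^*F_j|)_{j\geq0}\eqd\bigl(x^{(1)}\cdots x^{(j)}y^{(j+1)}\bigr)_{j\geq0},
\]
where the $(x^{(j)},y^{(j)})$ are iid copies of $(x_{\nu+1},\pi_{\nu+1}(A^{-1}))$.
\item If $\nu\geq1$, then for $u\geq1$ we have $\P(\|Z\|>u)\leq Cu^{-\beta}$, and $\P(|Zw|>u)\geq cu^{-\beta}$ for every unit vector $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Denote the matrices $A_0^{-1},B_0,A_{-1}^{-1},B_{-1},\dots$ by $M_0,M_{-1},M_{-2},\dots$, so that $\Pi_{0,-j}A_{-j}^{-1}=M_0M_{-1}\cdots M_{-2j}$. Put $E_{2n}=E^u_n$ and $E_{2n-1}=B_nE^u_{n-1}$ for $n\leq0$. Then $E_i=M_iE_{i-1}$, and $E_i$ is a function of $(M_l)_{l\leq i}$.

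Using independent extra randomness, choose $k_i$ uniformly among the unitary matrices whose first $\nu$ columns span $E_i$. The matrix $k_i^*M_ik_{i-1}$ is block upper triangular. Let $m_i$ be its lower right block, of size $W-\nu$.

Given $(M_l,k_l)_{l<i}$, the matrix $M_ik_{i-1}$ has the law of $M_i$. So the conditional law of $m_i$ does not depend on the conditioning, and the $m_i$ are independent. Each $m_i$ is isotropic. Left invariance comes from the choice of $k_i$. Right invariance comes from the invariance of $M_ik_{i-1}$ under unitary maps that fix $e_1,\dots,e_\nu$. Moreover $|m_ie_1|=\pi_{\nu+1}(M_ik_{i-1})$. Since $m_i^*\eqd m_i$, we get
\[
|v^*m_i|\eqd\pi_{\nu+1}(M_i)\qquad\text{for every unit vector }v .
\]
Put $F_j=m_0m_{-1}\cdots m_{-2j}$. Multiplying $v^*$ by one factor at a time gives (a).

The space $E^s_0$ is independent of all the $(M_i,k_i)$, and it is uniformly distributed because $B_1$ is right invariant. So $k_0^*E_0^s$ is uniform and independent of $(F_j)$. It is the range of $\binom Z1$, where $Z\eqd\Gamma_1\Gamma_2^{-1}$ for independent standard Gaussian matrices $\Gamma_1,\Gamma_2$ over $\F$. Therefore
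\[
k_0^*P_0^sk_0=\begin{pmatrix}0&Z\\0&1\end{pmatrix},\qquad
k_0^*\,G(0,-j)\,k_{-2j-1}=\begin{pmatrix}0&ZF_j\\0&F_j\end{pmatrix},
\]
which is \eqref{eq:row}.

Finally, $|\Gamma_2^{-1}e_1|^{-1}$ is the distance from the first row of $\Gamma_2$ to the span of the other rows. Hence $|Zw|\eqd|\Gamma|/|\Gamma'|$ for independent standard Gaussians $\Gamma\in\F^\nu$ and $\Gamma'\in\F$. This has a tail of order $u^{-\beta}$. Since $\|Z\|\leq\sum_i|Ze_i|$, we obtain (b).
\end{proof}

\begin{remark}\label{rem:reflect}
The reflection $n\mapsto-n$ turns $D$ into $-D'$, where $D'$ has the form \eqref{eq:D} with the roles of $A$ and $B$ exchanged. By Lemma \ref{lem:pivots}(a), this replaces $x_k$ by $1/x_{W+1-k}$ and $\nu$ by $W-\nu$. So for $\nu\geq1$, Lemma \ref{lem:compress} also describes $(\|G(0,j+1)\|)_{j\geq0}$, with $1/x_\nu$ in place of $x_{\nu+1}$.
\end{remark}

\section{Griffiths singularities}\label{sec:griffiths}

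Let $x$ be a positive random variable with $\E[\log x]<0$ and $\E[x^\beta]<\infty$. For $t\geq2$, define
\[
\omega_x(t)=\begin{cases}
t^{-\beta},&\E[x^\beta]<1,\\
t^{-\beta}\log t,&\E[x^\beta]=1,\\
t^{-\alpha},&\E[x^\beta]>1 .
\end{cases}
\]
In the last case, $\alpha$ is the unique root of $\E[x^\alpha]=1$ in $(0,\beta)$.

\begin{thm}\label{thm:griffiths}
Assume \textup{(I)}.
\begin{enumerate}[(a)]
\item If $\gamma_k=0$ for some $k$, then
\[
\lim_{\eps\to0}\cN_D(\eps)\log^2\eps=\tfrac12\Var(\log x_k).
\]
\item If $\gamma_\nu>0>\gamma_{\nu+1}$ with $1\leq\nu<W$, and $\E[x_{\nu+1}^s+x_\nu^{-s}]<\infty$ for some $s>\beta$, then
\[
\cN_D(1/t)\asymp\omega_{x_{\nu+1}}(t)+\omega_{1/x_\nu}(t),\qquad t\to\infty .
\]
\item If $\gamma_1<0$, $\E[x_1^\alpha]=1$ and $\E[x_1^s]<\infty$ for some $s>\alpha>0$, then $\cN_D(\eps)\asymp\eps^\alpha$ as $\eps\to0$. The same holds if $\gamma_W>0$, with $1/x_W$ in place of $x_1$.
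\end{enumerate}
\end{thm}

Part (b) is the statement \eqref{eq:intro2}. In part (c) with $\gamma_1<0$, the matrix $\sum_mG(0,m)G(0,m)^*$ is a matrix perpetuity of the kind studied in \cite{KS}.

\subsection{Auxiliary lemmas}

Assume that no $\gamma_k$ vanishes. For $\delta\in(0,1)$, put
\[
R_n=\Bigl(\sum_m\|G(n,m)\|^\delta\Bigr)^{1/\delta},\qquad
R'_m=\Bigl(\sum_n\|G(n,m)\|^\delta\Bigr)^{1/\delta}.
\]

\begin{lemma}\label{lem:columns}
If $R_0<\infty$ a.s., then $R_0'\eqd R_0$.
\end{lemma}

\begin{proof}
We have $(D^*\psi)_n=A_n^*\psi_n-B_{n+1}^*\psi_{n+1}$. Since $A^*\eqd A$ and $B^*\eqd B$, the reflection $n\mapsto-n$ turns $D^*$ into an operator with the law of $D$. Now $D^*G^*=1$, and the columns of $G^*$ tend to zero because every $R_n$ is finite. By uniqueness, the reflection of $G^*$ is the Green kernel of that operator. So it has the law of $G$.
\end{proof}

The next lemma passes from one row of $G$ to the density of states.

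\begin{lemma}\label{lem:schur}
Let $\omega(t)$ be $t^{-\alpha}$ or $t^{-\alpha}\log t$, and let $0<\delta<\min\{1,\alpha\}$. Assume that, for $t\geq2$,
\[
\P(R_0>t)\leq C\omega(t),\qquad\P\bigl(\sup_m\|G(0,m)\|>t\bigr)\geq c\,\omega(t).
\]
Then $\cN_D(1/t)\asymp\omega(t)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $G_L=(G(n,m))_{1\leq n,m\leq L}$. The matrix $D_L$ is invertible, and $D_LG_L-1$ vanishes outside its first block row. So $G_L-D_L^{-1}$ has rank at most $W$, and
\begin{align}\label{eq:NG}
\cN_D(1/t)=\lim_{L\to\infty}L^{-1}\E\bigl[\#\{j\colon s_j(G_L)\geq t\}\bigr].
\end{align}

Let $G^u_L$ be $G_L$ with zeros in every block row with $R_n>u$ and every block column with $R'_m>u$. An $\ell^1$ norm is at most the corresponding $\ell^\delta$ quasi-norm, so the Schur test gives $\|G_L^u\|\leq u$. The rank of $G_L-G_L^u$ is at most $W$ times the number of removed rows and columns. Taking $u=t/2$ and using Lemma \ref{lem:columns}, we get
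\[
\cN_D(1/t)\leq2W\,\P(R_0>t/2)\leq C\omega(t).
\]

For the lower bound, take $u=bt$ with a large constant $b$. Call $n\in\{1,\dots,L\}$ good if $R_n\leq bt$ and some $m\in\{1,\dots,L\}$ satisfies $\|G(n,m)\|>2t$ and $R_m'\leq bt$. For each good $n$ there is a unit vector $v_n$ supported at the site $n$ with $|(G_L^u)^*v_n|\geq2t$. These vectors are orthonormal. Since $s_j(G_L^u)\leq\min\{bt,s_j(G_L)\}$, it follows that
\[
3t^2\,\#\{\text{good }n\}\leq\Tr\bigl(G_L^u(G_L^u)^*-t^2\bigr)_+\leq b^2t^2\,\#\{j\colon s_j(G_L)\geq t\}.
\]
Take expectations, divide by $L$ and use \eqref{eq:NG}. By stationarity,
\begin{align*}
\tfrac13b^2\,\cN_D(1/t)&\geq\P\bigl(R_0\leq bt,\text{ and }\|G(0,m)\|>2t,\ R'_m\leq bt\text{ for some }m\bigr)\\
&\geq c\,\omega(2t)-\P(R_0>bt)-\sum_m\P\bigl(\|G(0,m)\|>2t,\ R_m'>bt\bigr).
\end{align*}
By stationarity again, the last sum equals
\[
\E\bigl[\#\{n\colon\|G(n,0)\|>2t\};\,R_0'>bt\bigr]\leq\E\bigl[(R'_0/t)^\delta;\,R_0'>bt\bigr].
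\]
Fix $\alpha'\in(\delta,\alpha)$. Then $\omega(bt)\leq Cb^{-\alpha'}\omega(t)$ for all $b\geq1$ and $t\geq2$. A dyadic decomposition shows that both subtracted terms are at most $Cb^{\delta-\alpha'}\omega(t)$. We conclude by choosing $b$ large.
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem \ref{thm:griffiths}]
The matrix $D_L$ is obtained from $\diag(A_n)\Delta_L(g)$ by deleting $W$ columns, so $D_L\approx\Delta_L(g)$. Part (a) follows from Lemma \ref{lem:isotri} and Proposition \ref{prop:count}.

We turn to (b). Fix $\delta\in(0,1)$ smaller than the exponents of $\omega_{x_{\nu+1}}$ and $\omega_{1/x_\nu}$. Write $x=x_{\nu+1}$ and $y=\pi_{\nu+1}(A^{-1})$. Since $x$ is the product of $y$ and an independent positive variable, $\E[y^s]<\infty$. With the notation of Lemma \ref{lem:compress}, put
\[
Y=\Bigl(\sum_{j\geq0}\|F_j\|^\delta\Bigr)^{1/\delta},\qquad Y_*=\sup_{j\geq0}\|F_j\| .
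\]
We have $\|F_j\|^\delta\leq\sum_i|e_i^*F_j|^\delta$. By Lemma \ref{lem:compress}(a), $Y^\delta$ is therefore at most a sum of $W-\nu$ scalar perpetuities, each with coefficients $(x^\delta,y^\delta)$.

If $\E[x^\beta]<1$, Minkowski's inequality gives $\E[Y^\beta]<\infty$, and clearly $Y_*>0$. Otherwise $\E[x^\alpha]=1$ for some $\alpha\in(0,\beta]$, and Theorem \ref{thm:goldie} gives
\begin{align}\label{eq:tails}
\P(Y>u)\leq Cu^{-\alpha},\qquad\P(Y_*>u)\geq cu^{-\alpha},\qquad u\geq1 .
\end{align}
For the second bound, choose $c_0\in(0,1)$ with $\P(y>c_0)\geq1/2$. Stop at the first $j$ with $x^{(1)}\cdots x^{(j)}>u/c_0$, and note that $y^{(j+1)}$ is independent of the past. Integrating the tails, we find in all three cases of the definition of $\omega_x$ that
\begin{align}\label{eq:trunc}
\E\bigl[\min\{1,Y/t\}^\beta\bigr]\leq C\omega_x(t),\qquad\E\bigl[\min\{1,Y_*/t\}^\beta\bigr]\geq c\,\omega_x(t).
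\end{align}

By \eqref{eq:row},
\[
\Bigl(\sum_{m\leq0}\|G(0,m)\|^\delta\Bigr)^{1/\delta}\leq(1+\|Z\|)\,Y .
\]
Since $Z$ is independent of $Y$, Lemma \ref{lem:compress}(b) and \eqref{eq:trunc} show that the left-hand side exceeds $t$ with probability at most $C\omega_x(t)$.

In the other direction, $Y<\infty$ implies that the supremum $Y_*$ is attained at some $j$. Let $w$ be a left singular vector of $F_j$ for its largest singular value. Then \eqref{eq:row} gives
\[
\sup_m\|G(0,m)\|\geq\max\{1,|Zw|\}\,Y_* .
\]
Condition on $(F_j)$. Lemma \ref{lem:compress}(b) and \eqref{eq:trunc} show that this exceeds $t$ with probability at least $c\,\omega_x(t)$.

By Remark \ref{rem:reflect}, the same two estimates hold for the entries with $m\geq1$, with $\omega_{1/x_\nu}$ in place of $\omega_x$. So Lemma \ref{lem:schur} applies, with $\omega$ the asymptotically larger of the two functions. This proves (b).

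In (c) with $\gamma_1<0$, we have $\nu=0$. Then $G(0,m)=0$ for $m\geq1$, and $Z$ is absent. So $R_0=Y$ and $\sup_m\|G(0,m)\|=Y_*$. For $\delta<\min\{1,\alpha\}$, the bounds \eqref{eq:tails} hold by the same argument, and Lemma \ref{lem:schur} applies. The case $\gamma_W>0$ follows by reflection.
\end{proof}

\subsection{The even--odd law}

\begin{corollary}\label{cor:evenodd}
Assume \textup{(I)} and $A\eqd B$, and write $\pi_k=\pi_k(B)$. If $W$ is odd, then
\[
\cN_D(\eps)\sim\frac{\Var(\log\pi_{(W+1)/2})}{\log^2\eps}.
\]
If $W=2\nu$ and $\E[\pi_{\nu+1}^s+\pi_\nu^{-s}]<\infty$ for some $s>\beta$, put $\varrho=\Cov(\pi_\nu^{-\beta},\pi_{\nu+1}^\beta)$. Then
\[
\cN_D(\eps)\asymp\begin{cases}\eps^\beta,&\varrho>0,\\ \eps^\beta\log(1/\eps),&\varrho=0,\\ \eps^\alpha,&\varrho<0,\end{cases}
\]
where in the last case $\alpha\in(0,\beta)$ solves $\E[\pi_{\nu+1}^\alpha]\,\E[\pi_\nu^{-\alpha}]=1$.
\end{corollary}

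\begin{proof}
By Lemma \ref{lem:pivots}(a), $x_k\eqd\pi_k(B)/\pi_{W+1-k}(A)\eqd1/x_{W+1-k}$. So $\gamma_k=-\gamma_{W+1-k}$. For odd $W$ the middle exponent vanishes, and Theorem \ref{thm:griffiths}(a) applies. The variance in that theorem is positive by Lemma \ref{lem:pivots}(c).

For $W=2\nu$, the strict ordering gives $\gamma_\nu>0>\gamma_{\nu+1}$. By Lemma \ref{lem:pivots}(b),
\[
\E[x_{\nu+1}^\beta]=\E[x_\nu^{-\beta}]=\E[\pi_{\nu+1}^\beta]\,\E[\pi_\nu^{-\beta}]=1-\varrho ,
\]
and Theorem \ref{thm:griffiths}(b) applies.
\end{proof}

\begin{example}\label{ex:gauss}
Let $A$ and $B$ have iid standard Gaussian entries in $\F$, with $W\geq2$. By Bartlett's decomposition the pivots are independent, and $\pi_k^2$ has a gamma law of shape $\beta(W+1-k)/2$. In particular $\varrho=0$, and Corollary \ref{cor:evenodd} gives
\[
\cN_D(\eps)\sim\frac{\Psi'(\beta(W+1)/4)}{4\log^2\eps}\quad(W\text{ odd}),\qquad
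\cN_D(\eps)\asymp\eps^\beta\log(1/\eps)\quad(W\text{ even}),
\]
where $\Psi$ is the digamma function. These are the two lines of \eqref{eq:BMF}.

Dimerization corresponds to replacing $B$ by $e^\mu B$. Then, for $-\beta(W+1-k)<s<\beta k$,
\[
\E[x_k^s]=e^{\mu s}\,\frac{\Gamma\bigl(\frac{\beta(W+1-k)+s}2\bigr)\,\Gamma\bigl(\frac{\beta k-s}2\bigr)}{\Gamma\bigl(\frac{\beta(W+1-k)}2\bigr)\,\Gamma\bigl(\frac{\beta k}2\bigr)} .
\]
One of the three parts of Theorem \ref{thm:griffiths} applies for every $\mu\in\R$. There are $W$ critical values of $\mu$, each with a Dyson singularity. In each of the $W+1$ phases that they separate, the exponent is determined by this formula.
\end{example}

\begin{example}
Both signs of $\varrho$ occur. Let $W$ be even, and multiply each Gaussian block by an independent copy of a nonconstant scalar $z\in[1,2]$. Then
\[
1-\varrho=\E[z^\beta]\,\E[z^{-\beta}]>1,
\]
so $\cN_D(\eps)\asymp\eps^\alpha$ with $\alpha<\beta$.

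On the other hand, let $W=2$, and let $A$ and $B$ be isotropic with singular values $2$ and $1/2$. Then $\pi_2=1/\pi_1$, so $\varrho=\Var(\pi_1^{-\beta})>0$. Hence $\cN_D(\eps)\asymp\eps^\beta$, without a logarithm.
\end{example}

\appendix

\section{Random hopping on a strip}\label{app:strip}

\begin{proof}[Proof of Corollary \ref{cor:strip}]
The operator has the form \eqref{eq:H}. The matrix $J_n=\diag(J_{n,j})$ holds the horizontal weights. The matrix $V_n$ is tridiagonal with zero diagonal, and it holds the vertical weights. Assumption (i) of Theorem \ref{thm:dyson} is clear. We verify (ii) with $q=2$ and locate the vanishing exponents.

\emph{The two sublattices.} Write $\phi_n=(y_n,z_n)$. Put $u_{n,j}=z_{n,j}$ if $n+j$ is even, and $u_{n,j}=y_{n,j}$ if $n+j$ is odd. By \eqref{eq:T}, $u_n=U_n\Lambda_nu_{n-1}$. Here $\Lambda_n$ is diagonal, with $j$th entry $1/J_{n,j}$ if $n+j$ is even and $-J_{n,j}$ if $n+j$ is odd, and
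\[
U_n=1-\sum_{j\colon n+j\text{ odd}}\ \sum_{j'=j\pm1}(V_n)_{jj'}\,e_{jj'} .
\]
The matrix units $e_{jj'}$ in this sum have pairwise zero products, and each vertical bond of the $n$th column appears once. The remaining coordinates of $\phi_n$ also evolve autonomously.

The matrices $T_n$ preserve the symplectic form $y\cdot z'-z\cdot y'$. The two groups of coordinates span complementary Lagrangian subspaces. So, in suitable bases,
\[
T_2T_1=g\oplus(g^\top)^{-1},\qquad g=U_2\Lambda_2U_1\Lambda_1 .
\]

\emph{The Zariski closure.} Let $\sG'$ be the Zariski closure of the group generated by the support of $g$. Choose nonzero $t,t'$ in the support of the weights with $|t|\neq|t'|$.

Changing one weight in $U_2$ from $t$ to $t'$ shows that $1+(t-t')e_{jj'}\in\sG'$ for $j$ odd and $j'=j\pm1$. So $\sG'$ contains the corresponding one-parameter subgroups, and hence every value of $U_2$. Changing one weight in $\Lambda_2$ now gives a diagonal element of $\sG'$ whose entries all equal one, except for a single entry of modulus different from one. So $\sG'$ contains all invertible diagonal matrices. It therefore contains every value of $U_1$, and with them the subgroups $1+\R e_{jj'}$ for $j$ even and $j'=j\pm1$.

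These elements generate $\mathrm{GL}_W(\R)$. So (ii) holds with $\sG\cong\mathrm{GL}_W(\R)$. The weights are $\pm\mathsf e_1,\dots,\pm\mathsf e_W$, where $\mathsf e_k$ is the $k$th coordinate on $\fa=\R^W$. By Theorem \ref{thm:BQ}(a), $\lambda_1>\dots>\lambda_W$.

\emph{Reflection symmetry.} Let $\Theta=\diag((-1)^j)$. Then $U_m^{-1}=\Theta U_m\Theta$ and $\Lambda_{m+1}^{-1}\eqd-\Lambda_m$. In the product
\[
(U_{2n}\Lambda_{2n}\cdots U_1\Lambda_1)^{-1}=\Lambda_1^{-1}\,(U_1^{-1}\Lambda_2^{-1})\cdots(U_{2n-1}^{-1}\Lambda_{2n}^{-1})\,U_{2n}^{-1},
\]
the brackets are independent, and the $m$th has the law of $-\Theta U_m\Lambda_m\Theta$. This law depends only on the parity of $m$. So the product of the brackets has the law of $-\Theta U_{2n-1}\Lambda_{2n-1}\cdots U_1\Lambda_1\Theta$. The two outer factors do not affect growth rates. Thus the product and its inverse have the same Lyapunov exponents, that is, $\lambda_k=-\lambda_{W+1-k}$.

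If $W$ is even, the strict ordering shows that no exponent vanishes, and Theorem \ref{thm:dyson} gives the power bound. If $W$ is odd, then $\lambda_{(W+1)/2}=0$. For $W\geq3$, the weight $\mathsf e_{(W+1)/2}$ does not vanish on the traceless diagonal matrices, so $\Sigma^2>0$. For $W=1$ we have $\Sigma^2=2\Var(\log|t|)>0$, in agreement with \eqref{eq:dyson1}.
\end{proof}

\end{document}
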